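\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{exs}[thm]{Examples}
\theoremstyle{remark}
\newtheorem{rems}[thm]{Remarks}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Prim}{\operatorname{Prim}}
\newcommand{\hocolim}{\operatorname*{hocolim}}
\newcommand{\Sinfty}{\Sigma^{\infty}}
\newcommand{\Oinfty}{\Omega^{\infty}}
\newcommand{\sm}{\wedge}
\newcommand{\ra}{\rightarrow}
\newcommand{\xra}{\xrightarrow}

\begin{document}

\title[Gray's theorem for finite complexes]{Gray's theorem for finite complexes, and gaps in the torsion of homotopy groups}
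\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Gray showed that, for $p$ odd, the homotopy groups of $S^{2n+1}$ contain elements of order $p^n$ in an arithmetic progression of degrees. For $n\geq 11$, we prove the same for every simply connected finite complex $X$ such that $\pi_{2n+1}(X)$ is infinite. The order $p^n$ is best possible. We also prove a version at the prime 2, and show that the degrees in which $\pi_*(X)$ has $p$--torsion have bounded gaps, for every simply connected finite complex $X$ with nontrivial mod $p$ homology. The proof plays the finiteness of the stages of the Goodwillie tower of $\Sinfty\Omega X$ against a $K$--theory calculation for the Bousfield--Kuhn functor.
\end{abstract}

\maketitle

\section{Introduction and main results}\label{intro}

This paper addresses two questions about a simply connected finite complex $X$. How large must the torsion in $\pi_*(X)$ be, if one knows only $\pi_*(X)\otimes\Q$? And how sparse can the set of degrees containing torsion be? We write $\exp_p(X)$ for the supremum of the orders of the $p$--primary torsion elements of $\pi_*(X)$.

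For spheres and odd $p$, the answers are classical. Gray \cite{gray} desuspended the image of $J$, and found an element of order $p^n$ in $\pi_{2n+2j(p-1)p^{n-1}}(S^{2n+1})$ for every $j\geq 1$. Cohen, Moore and Neisendorfer \cite{cmn,neis} then proved that $\exp_p(S^{2n+1})=p^n$.

Given $\alpha\in\pi_{2n+1}(X)$ of infinite order, one can compose $\alpha$ with Gray's elements and try to detect the results in $K$--theory. Selick \cite{selick} and Boyde \cite{boyde} have carried out arguments of this kind for suspensions. In general the composites may vanish, as one can attach cells to kill them. Our theorem says that torsion of the same order must then appear elsewhere.

\begin{thm}\label{main}
Let $X$ be a simply connected finite complex such that $\pi_{2n+1}(X)$ is infinite.

\noindent{\bf (a)} If $p$ is odd and $n\geq 11$, then $\pi_{2t}(X)$ contains an element of order $p^n$ for every $t$ in some infinite arithmetic progression.

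\noindent{\bf (b)} If $n\geq 24$, then $\pi_{2t}(X)$ contains an element of order $2^{n-1}$ for every $t$ in some infinite arithmetic progression.
\end{thm}

Thus spheres have the smallest exponents that their rational homotopy allows.

\begin{cor}\label{spheres cor}
Let $p$ be odd and $m\geq 22$. If $X$ is a simply connected finite complex such that $\pi_m(X)$ is infinite, then $\exp_p(X)\geq\exp_p(S^m)$.
\end{cor}

Our answer to the second question needs no numerical hypothesis.

\begin{thm}\label{gaps}
Let $p$ be any prime, and let $X$ be a simply connected finite complex with $\tilde H_*(X;\Z/p)\neq 0$. There is an integer $D$ such that, among any $D$ consecutive homotopy groups of $X$, at least one contains an element of order $p$.
\end{thm}

The closest earlier result for arbitrary $X$ and $p$ is the theorem of McGibbon and Neisendorfer \cite{mn}, conjectured by Serre: under the hypotheses of Theorem \ref{gaps}, infinitely many homotopy groups contain an element of order $p$. It gives no information about higher orders, or about the spacing of the degrees.

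The proof of Theorem \ref{main} has three steps. We describe them for $p$ odd.
\begin{itemize}
\item Since $X$ is finite, there is a stable map $\Omega X\ra S^{2n}$ of nonzero degree on $\alpha$. This bounds a Chern character denominator on $K_0(\Omega X)$.
\item If $Y$ has only odd cells, with attaching maps divisible by $p^{10}$, then the primitives of $K_0(\Omega Y;\Z/p^\infty)$ killed by the transpose of $\psi^p$ come from $v_1$--periodic homotopy, up to elements of order $p$.
\item If the theorem fails, this lets us extend $\alpha$ over a sequence of such complexes, one cell at a time. Each cell multiplies the denominator by $p$, so the bound is eventually violated.
\end{itemize}

\begin{exs}
The sphere $S^{2n+1}$ shows that $p^n$ cannot be improved in part (a). So does any $X$ whose last infinite homotopy group is $\pi_{2n+1}(X)$, at all but finitely many primes, by the loop space decomposition of \cite{mw}.

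Finiteness is needed, as $SU$ and $K(\Z,2n+1)$ show. The skeleta of $K(\Z,2n+1)$ show that the progression must depend on $X$.
\end{exs}

\begin{rems}
{\bf (a)} Moore conjectured that $\exp_p(X)$ is finite exactly when $\pi_*(X)\otimes\Q$ is finite dimensional. Rationally trivial complexes with infinite exponent have just been found \cite{hlwy,ikms}, so rational homotopy gives no upper bound for the exponent. Theorem \ref{main} gives a lower bound. With Lemma \ref{odd lemma}, it shows in particular that $\exp_p(X)=\infty$ for all $p$ when $\pi_*(X)\otimes\Q$ is infinite dimensional. For special cases of this last statement, see \cite{selick,stelzer,huang}.

{\bf (b)} The thresholds 11 and 24 come from the multiplicative structures on Moore spectra used in Appendix \ref{appendix}. We expect the theorem to hold for smaller $n$ too, but we have not proved this.

{\bf (c)} The second step is modelled on Bousfield's calculations \cite{b99,b05}, which concern odd spheres and certain $H$--spaces with exterior $K$--theory. Our spaces $\Omega Y$ are not of that kind, and need a different argument.
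\end{rems}

\begin{notation}
Spaces are pointed, and generalized homology and cohomology are reduced. We write $P^m(a)=S^{m-1}\cup_a e^m$, and $A[a]$ for the subgroup of $A$ killed by $a$. The spectra $K$, $\hat K$ and $\bar K$ are $p$--local, $p$--adic and mod $p$ complex $K$--theory, and $L$ is localization with respect to $\bar K$. We put
$$(\epsilon,\ell,q)=(0,3,p^5)\ \text{ if $p$ is odd},\qquad (\epsilon,\ell,q)=(1,5,2^{11})\ \text{ if $p=2$}.$$
These choices ensure two things. First, $P^\ell(p)$ has an {\em Adams map}, that is, a $K$--equivalence $\Sigma^dP^\ell(p)\ra P^\ell(p)$ with $d>0$ even \cite{cn}. Second, the Moore spectrum $S/q$ is an $E_{\ell+1}$--ring. Indeed, Burklund \cite{burklund} shows that $S/p^a$ is an $E_m$--ring if $p$ is odd and $a\geq m+1$, or if $p=2$ and $a\geq\frac32(m+1)$.
\end{notation}

The first step is in \S\ref{tower section}. The second occupies \S\ref{phi section} and \S\ref{admissible section}, with one proof deferred to Appendix \ref{appendix}. Theorem \ref{main} and its corollary are proved in \S\ref{main section}, and Theorem \ref{gaps} in \S\ref{gaps section}.

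\section{Two consequences of finiteness}\label{tower section}

In this section, $X$ is a simply connected finite complex.

The Goodwillie tower of $\Sinfty\Omega X$ is a tower of spectra $P_j(X)$ under $\Sinfty\Omega X$, with $P_0(X)=*$. The fiber of $P_j(X)\ra P_{j-1}(X)$ is $(\Sigma^{-1}\Sinfty X)^{\sm j}$, and the connectivity of $\Sinfty\Omega X\ra P_j(X)$ tends to infinity with $j$. See \cite{goodwillie,arone}, or \cite[\S 2]{kuhn nonreal}. The next proposition is the only use of finiteness in the proof of Theorem \ref{main}. Iriye \cite{iriye} has a related unstable result.

\begin{prop}\label{cohomotopy}
If $\beta:S^{2n}\ra\Omega X$ has infinite order, there is a stable map $g:\Sinfty\Omega X\ra S^{2n}$ such that $g\circ\Sinfty\beta$ has nonzero degree.
\end{prop}

\begin{proof}
The rational Hurewicz map of a connected loop space is injective, so $\beta$ is nonzero in $H_{2n}(P_j(X);\Q)$ for large $j$. The spectrum $P_j(X)$ is finite. Hence every class in $H^{2n}(P_j(X);\Q)$ has a nonzero multiple that is induced by a map to $S^{2n}$.
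\end{proof}

The following standard fact lets us restrict attention to odd degrees.

\begin{lem}\label{odd lemma}
If $m$ is even and $\pi_m(X)$ is infinite, then $\pi_i(X)$ is infinite for some odd $i\geq 2m-1$.
\end{lem}

\begin{proof}
Suppose not, and let $x$ be a generator of degree $m$ in the minimal Sullivan model of the $(m-1)$--connected cover of $X$. For degree reasons, $x$ and all the odd generators are cocycles. Killing the generators other than $x$ therefore gives a cochain map to $\Q[x]$, and so no power of $x$ is a coboundary. But the cover has finite rational category, by the mapping theorem of \cite{fh}.
\end{proof}

\section{The $K$--theory of the Bousfield--Kuhn functor}\label{phi section}

\subsection{Operations}

For a spectrum $E$, the groups $\hat K^i(E)$ and $\bar K^i(E)$ are the Pontryagin duals of $K_i(E;\Z/p^\infty)$ and $\bar K_i(E)$, and the corresponding Bockstein sequences are dual. We write $\langle\ ,\ \rangle$ for the pairings, with values in $\Z/p^\infty$.

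For a connected space $Z$, let
$$M(Z)=K_0(Z;\Z/p^\infty),$$
and let $\Prim(Z)\subseteq M(Z)$ be the kernel of the map induced by the reduced diagonal $Z\ra Z\sm Z$. Let $V:M(Z)\ra M(Z)$ be the transpose of the unstable operation $\psi^p$ on $\hat K^0(Z)$.

For an integer $k$ prime to $p$, the stable operation $\psi^k$ acts on $K_{2s}$, with any coefficients. Transporting it to $K_0$ by Bott periodicity gives an operation $\psi^k_s$. We call a class {\em $s$--fixed} if it is fixed by $\psi^k_s$ for all such $k$.

Call $Z$ {\em even} if $H_*(Z;\Z)$ is free, of finite type, and concentrated in even degrees. In this case, the Chern character embeds $K_0(Z)$ as a lattice in $\bigoplus_{t>0}H_{2t}(Z;\Q)$, with quotient $M(Z)$. Also $\bar K_0(Z)=M(Z)[p]$ and $\bar K_{-1}(Z)=0$. The operations are induced by the rational automorphisms
\begin{equation}\label{weights}
V=p^t\quad\text{and}\quad\psi_s^k=k^{s-t}\quad\text{on }H_{2t}(Z;\Q).
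\end{equation}

\subsection{The functor $\Phi$}

The height one Bousfield--Kuhn functor $\Phi$ takes spaces to $L$--local spectra. We use the following properties; see \cite{b01,kuhn guide}.
\begin{itemize}
\item[($\Phi$1)] $\Phi$ preserves finite homotopy limits, and $\Phi\Oinfty E\simeq LE$ naturally in the spectrum $E$.
\item[($\Phi$2)] If $C=P^m(p^a)$ has an Adams map $v:\Sigma^dC\ra C$, there is a natural equivalence
$$\Oinfty F(C,\Phi Z)\simeq\hocolim_j\Map_*(\Sigma^{jd}C,Z).$$
For $Z=\Oinfty E$, this is the usual description of the function spectrum $F(C,LE)$ as a telescope.
\end{itemize}
We set
$$h_*(Z)=K_*(\Phi Z;\Z/p^\infty)\quad\text{and}\quad\bar h_*(Z)=\bar K_*(\Phi Z).$$
These 2--periodic functors commute with finite products and, by ($\Phi$2), with sequential homotopy colimits. There is an exact sequence
\begin{equation}\label{bockstein}
h_1\ra\bar h_0\ra h_0\xra{p}h_0\xra{\delta}\bar h_{-1}\ra h_{-1}.
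\end{equation}

Applying $\Phi$ to $Z\ra\Oinfty\Sinfty Z$ gives a natural map $\lambda:\Phi Z\ra L\Sinfty Z$. We also write $\lambda$ for the induced maps $h_0(Z)\ra M(Z)$ and $\bar h_*(Z)\ra\bar K_*(Z)$. For any $\xi:Z\ra\Oinfty E$, the map $\Phi\xi$ is $\lambda$ followed by the localized adjoint of $\xi$.

The basic calculation is due to Mahowald \cite{mahowald} and Thompson \cite{thompson}. We state the Pontryagin dual of the form given by Bousfield \cite{b99,b05}.

\begin{prop}\label{sphere}
For $t\geq1$, we have $h_0(S^{2t+1})=0$, and $\lambda$ maps $h_1(S^{2t+1})$ isomorphically onto the subgroup of order $p^t$ in $K_1(S^{2t+1};\Z/p^\infty)=\Z/p^\infty$.
\end{prop}

Let $B$ be the identity component of $\Oinfty\hat K$, so that $\psi^p$ is represented by a map $B\ra\Oinfty\hat K$.

\begin{lem}\label{primitive}
$\Phi(\psi^p)$ is null, and $\lambda h_0(Z)\subseteq\Prim(Z)$ for all connected $Z$.
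\end{lem}

\begin{proof}
The map $\psi^p$ is multiplication by $p^t$ on $\pi_{2t}$. By ($\Phi$2), $\Phi(\psi^p):\hat K\ra\hat K$ is zero on mod $p^a$ homotopy for all $a$, and hence on homotopy. A self map of $\hat K$ is determined by its effect on homotopy groups.

The reduced diagonal factors through $Z\times Z\ra Z\sm Z$. This is null on each factor, and $\Phi(Z\times Z)\simeq\Phi Z\vee\Phi Z$, so $\Phi$ takes it to a null map. Now use the naturality of $\lambda$.
\end{proof}

The next lemma turns classes in $h_0(Z)$ into maps of spaces.

\begin{lem}\label{realize}
Let $z\in h_0(Z)$ be $s$--fixed. There are $a,d\geq1$ such that, for every sufficiently large $t\equiv s\pmod d$, some map $f:P^{2t}(p^a)\ra Z$ has $p^\epsilon\lambda z$ in the image of $f_*:M(P^{2t}(p^a))\ra M(Z)$.
\end{lem}

\begin{proof}
The spectrum $E=\Phi Z\sm S/p^\infty$ is $K$--local and $p$--torsion. By \cite[\S4]{b79}, it is the fiber of $\psi^k-1$ on $KO\sm E$, for a suitable $k$ prime to $p$. Regard $z$ as an element of $K_{2s}(E)$. Its realification is fixed by $\psi^k$, and so comes from $\pi_{2s}(E)$. Complexifying, we see that $z+\psi^{-1}z=2z$ is a Hurewicz image. Hence so is $p^\epsilon z$.

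Thus, for some $a$, there is a stable map $c:P^{2s}(p^a)\ra\Phi Z$ having $p^\epsilon z$ in its image on $K_0(-;\Z/p^\infty)$. Choose a stable Adams map $v$ of this Moore spectrum, of degree $2d$. It is defined on $P^m(p^a)$ for all large $m$. By ($\Phi$2), applied to $Z\ra\Oinfty\Sinfty Z$, the composite $\lambda\circ c\circ v^j$ is induced by a map of spaces $P^{2s+2jd}(p^a)\ra Z$ for all large $j$. As $v$ is a $K$--equivalence, these maps have the required property.
\end{proof}

\subsection{A secondary pairing}

\begin{lem}\label{pairing}
Let $Z$ be connected. Given $\xi\in\hat K^0(Z)$ with $\psi^p\xi$ divisible by $p$, and $u\in\bar h_{-1}(Z)$ with $\lambda u=0$, there is an element $\sigma(\xi,u)\in\Z/p\subset\Z/p^\infty$, with the following properties.

\noindent (i) For $f:Z\ra Z'$, we have $\sigma(\xi',f_*u)=\sigma(f^*\xi',u)$ whenever $\psi^p\xi'$ is divisible by $p$ and $\lambda u=0$.

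\noindent (ii) If $Z$ is even, $\psi^p\xi=p\eta$, and $z\in h_0(Z)$, then $\sigma(\xi,\delta z)=\pm\langle\eta,\lambda z\rangle$.
\end{lem}

\begin{proof}
Let $U$ be the homotopy pullback of
$$B\xra{\psi^p}\Oinfty\hat K\xleftarrow{p}\Oinfty\hat K,$$
and let $\eta_U:U\ra\Oinfty\hat K$ be the projection to the right hand term. Fix a nullhomotopy of $\Phi(\psi^p)$. It lifts $\Phi\eta_U$ to a map $\rho$ from $\Phi U$ to the fiber $\Sigma^{-1}\bar K$ of $p:\hat K\ra\hat K$. Choose a lift $\tilde\xi:Z\ra U$ of $\xi$, and put
$$\sigma(\xi,u)=\langle\rho\circ\Phi\tilde\xi,u\rangle.$$

The map $U\ra B$ is a principal fibration with fiber $\Oinfty\Sigma^{-1}\bar K$. So two lifts differ by the action of some $\zeta:Z\ra\Oinfty\Sigma^{-1}\bar K$. Since $\Phi$ preserves products, the two maps $\Phi Z\ra\Phi U$ differ by a map that factors through $\Phi\zeta$, and hence through $\lambda$. As $\lambda u=0$, the element $\sigma(\xi,u)$ does not depend on the lift, and (i) follows.

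In (ii), $\hat K^0(Z)$ is torsion free, so $\eta=\eta_U\circ\tilde\xi$. The Bockstein of $\rho\circ\Phi\tilde\xi$ is then $\Phi\eta=\lambda^*\eta$, and the formula is the duality of the Bockstein sequences.
\end{proof}

\section{Complexes with divisible attaching maps}\label{admissible section}

\begin{defn}
A finite complex $Y$ is {\em admissible} if
$$Y=S^{2t_0+1}\cup e^{2t_1+1}\cup\dots\cup e^{2t_j+1},\qquad \ell\leq t_0<t_1<\dots<t_j,$$
where each attaching map is divisible by $q^2$ in the homotopy of the preceding skeleton.
\end{defn}

Fix an admissible $Y$. We compare it with a wedge of spheres by means of Moore spaces. Put
$$Y^0=\bigvee_iS^{2t_i+1},\qquad W=\bigvee_iP^{2t_i+1}(q^2),\qquad W'=\bigvee_iP^{2t_i+1}(q).$$
Let $\pi:W\ra Y^0$ be the pinch map. Let $\iota:W'\ra W$ be the standard map, of degree 1 on the top cells and degree $q$ on the bottom cells. Dividing the attaching maps of $Y$ by $q^2$ gives a map $\phi:W\ra Y$ that takes the $i$th Moore space into the $(2t_i+1)$--skeleton, with degree one on the top cell. For $i=0$, we use the pinch map.

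Write $G=\Omega Y$ and $G^0=\Omega Y^0$, and keep the names $\pi,\iota,\phi$ for the looped maps. The Adams--Hilton model \cite{ah} of $G$ has generators in even degrees only. Thus $H_*(G;\Z)$ is a tensor algebra on classes of degrees $2t_i$, and $G$ is even. The same holds for $G^0$.

\begin{prop}\label{comparison}
\noindent (i) The maps
$$(\phi\iota)_*:\bar h_*(\Omega W')\ra\bar h_*(G)\quad\text{and}\quad(\pi\iota)_*:\bar h_*(\Omega W')\ra\bar h_*(G^0)$$
are onto, and have the same kernel.

\noindent (ii) $\iota_*:\bar K_{-1}(\Omega W')\ra\bar K_{-1}(\Omega W)$ is zero.

\noindent (iii) There is an isomorphism $\Theta:M(G)\ra M(G^0)$ such that $\Theta\phi_*=\pi_*$ on $M(\Omega W)$. Its restriction to $M(G)[p^2]$ commutes with $V$ and all the $\psi_s^k$, and takes $\Prim(G)[p^2]$ onto $\Prim(G^0)[p^2]$.
\end{prop}

This is proved in Appendix \ref{appendix}.

The group $K_0(G^0)$ has a basis of monomials in spherical classes, and each of these is homogeneous under the Chern character. So (\ref{weights}) and part (iii) give the following.

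\begin{cor}\label{small torsion}
$V$ vanishes on $M(G)[p^2]$, and the action of $\psi^k_s$ on $M(G)[p]$ depends only on $k$ modulo $p$.
\end{cor}

In particular, $\psi^p\xi$ is divisible by $p$ for all $\xi\in\hat K^0(G)$. Thus $\sigma$ is defined on all of $\hat K^0(G)\times\bar h_{-1}(G)$, and likewise for $G^0$.

\begin{prop}\label{mod p}
\noindent (i) $\lambda:h_0(G)\ra M(G)$ is injective.

\noindent (ii) If $y\in\Prim(G)[p^2]$, then $py\in\lambda\bar h_0(G)$.

\noindent (iii) If $u\in\bar h_{-1}(G)$ is nonzero, then $\sigma(\xi,u)\neq0$ for some $\xi\in\hat K^0(G)$.
\end{prop}

\begin{proof}
We first treat $G^0$. By Hilton's theorem \cite{hilton}, it is a weak product of spaces $\Omega S^{2t+1}$ with $t\geq\ell$, one for each basic product $w$. So $h_*(G^0)$ and $\bar h_*(G^0)$ are the direct sums of the corresponding groups for the factors.

On one factor, let $\xi\in\hat K^0(\Omega S^{2t+1})$ be obtained by looping a generator of $\hat K^1(S^{2t+1})$, so that $\psi^p\xi=p^t\xi$. By Proposition \ref{sphere}, the odd groups $h_{\pm1}(\Omega S^{2t+1})$ vanish, and $h_0(\Omega S^{2t+1})$ is generated by a class $z$ such that both $z$ and $\langle\xi,\lambda z\rangle$ have order $p^t$. By (\ref{bockstein}), $\bar h_{-1}(\Omega S^{2t+1})=\Z/p$, and each of its nonzero elements is $\delta z$ for such a generator $z$. Lemma \ref{pairing}(ii) gives
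$$\sigma(\xi,\delta z)=\pm p^{t-1}\langle\xi,\lambda z\rangle\neq0.$$
Projecting to the factors proves (i) and (iii) for $G^0$, and shows that $\lambda$ is also injective on $\bar h_0(G^0)$.

For (ii), identify each basic product $w$ with its Hurewicz image, which is primitive. The ordered monomials in these form a basis of $K_0(G^0)$, by the Poincar\'e--Birkhoff--Witt theorem. The reduced coproducts of distinct monomials involve disjoint sets of basis tensors. For a monomial of length at least two, some coefficient of the reduced coproduct is not divisible by $p^2$: there is a coefficient 1 if two different letters occur, and the greatest common divisor of the $\binom mi$ with $0<i<m$ is 1 or a prime. Therefore, if $y\in\Prim(G^0)[p^2]$, then $py$ is a linear combination of the classes $w/p$.

The same reasoning applies to the single factor $\Omega S^{2t+1}$ indexed by $w$, and to $y=\lambda(p^{t-2}z)$, which is primitive by Lemma \ref{primitive}. It shows that $\lambda(p^{t-1}z)$ is a unit multiple of $w/p$. As $p^{t-1}z$ has order $p$, it comes from $\bar h_0$. This proves (ii) for $G^0$.

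Now we pass to $G$. Say that $u\in\bar h_*(G)$ {\em corresponds} to $u^0\in\bar h_*(G^0)$ if both are images of one class $u'\in\bar h_*(\Omega W')$. By Proposition \ref{comparison}(i), this is an isomorphism between the two groups. In degree 0, Proposition \ref{comparison}(iii) shows that $\Theta\lambda u=\lambda u^0$. So (ii) carries over to $G$, as does the injectivity of $\lambda$ on $\bar h_0$. The latter implies (i), because every element of order $p$ in the $p$--torsion group $h_0(G)$ comes from $\bar h_0(G)$.

For (iii), let $u\neq0$ correspond to $u^0$ through $u'$. Choose $\xi^0$ with $\sigma(\xi^0,u^0)\neq0$, and let $\xi\in\hat K^0(G)$ be the character $\xi^0\circ\Theta$ of $M(G)$. Then $\phi^*\xi=\pi^*\xi^0$. By Proposition \ref{comparison}(ii), $\lambda\iota_*u'=0$. So Lemma \ref{pairing}(i) applies, and gives
$$\sigma(\xi,u)=\sigma(\phi^*\xi,\iota_*u')=\sigma(\pi^*\xi^0,\iota_*u')=\sigma(\xi^0,u^0)\neq0.\qedhere$$
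\end{proof}

These mod $p$ statements control classes of arbitrarily large order, by way of the following divisibility criterion.

\begin{cor}\label{pure}
Let $z\in h_0(G)$. If $\lambda z=py$ for some $y\in M(G)$ with $Vy=0$, then $z$ is divisible by $p$.
\end{cor}

\begin{proof}
Given $\xi\in\hat K^0(G)$, write $\psi^p\xi=p\eta$. Then
$$\pm\sigma(\xi,\delta z)=\langle\eta,py\rangle=\langle\psi^p\xi,y\rangle=\langle\xi,Vy\rangle=0.$$
So $\delta z=0$, by Proposition \ref{mod p}(iii). Now use (\ref{bockstein}).
\end{proof}

\begin{thm}\label{key}
Let $Y$ be admissible, and let $y\in\Prim(\Omega Y)$ satisfy $Vy=0$. Then $py=p\lambda z$ for some $z\in h_0(\Omega Y)$. If $y$ is $s$--fixed, then $z$ can be chosen to be $s$--fixed.
\end{thm}

\begin{proof}
We prove the first statement by induction on the order of $y$. If $py=0$, take $z=0$. Otherwise, the inductive hypothesis for $py$ gives
$$py=\lambda z_1+u,\qquad pu=0.$$
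Since $M(G)$ is divisible, $u=pu_1$ for some $u_1$, and $Vu_1=0$ by Corollary \ref{small torsion}. As $\lambda z_1=p(y-u_1)$, Corollary \ref{pure} shows that $z_1=pz_2$ for some $z_2$. Thus $u=p(y-\lambda z_2)$, and $y-\lambda z_2\in\Prim(G)[p^2]$ by Lemma \ref{primitive}. By Proposition \ref{mod p}(ii), $u=\lambda z_3$ for some $z_3\in h_0(G)$. As $\lambda z_3=pu_1$, Corollary \ref{pure} applies again, and $z_3=pz_4$. Hence $py=p\lambda(z_2+z_4)$.

Now let $y$ be $s$--fixed, and write $\lambda z=y+u$ with $pu=0$. Replace $z$ by $\frac1{p-1}\sum_{k=1}^{p-1}\psi_s^kz$. This replaces $u$ by its average, which is $s$--fixed by Corollary \ref{small torsion}. So $\lambda z$ is now $s$--fixed. Since $\lambda$ is injective and commutes with the $\psi^k_s$, so is $z$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{main section}

Let $\alpha\in\pi_{2n+1}(X)$ have infinite order, and put $r=n-1-\epsilon$. The lower bound on $n$ says precisely that $q^2$ divides $p^r$. Let $\mathcal T$ be the set of $t$ such that $p^r$ kills the $p$--primary torsion of $\pi_{2t}(X)$. Suppose that the theorem fails. Then
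\begin{equation}\label{assumption}
\mathcal T\text{ meets every infinite arithmetic progression.}
\end{equation}

Apply Proposition \ref{cohomotopy} to the adjoint of $\alpha$. We get a stable map $g:\Sinfty\Omega X\ra S^{2n}$, whose degree on this adjoint is an integer $\Delta\neq0$. Fix $N\geq1$ such that $p^N$ does not divide $\Delta$.

\begin{lem}\label{construction}
For $0\leq j\leq N$, there are
\begin{itemize}
\item an admissible complex $Y_j=S^{2t_0+1}\cup e^{2t_1+1}\cup\dots\cup e^{2t_j+1}$ with $t_0=n$,
\item an extension $F_j:Y_j\ra X$ of $\alpha$,
\item for $0\leq i\leq j$, the Hurewicz image $b_i\in K_0(\Omega Y_j)$ of a map $S^{2t_i}\ra\Omega Y_j$, which for $i=0$ is the bottom cell, and
\item for $0\leq i\leq j$, numbers $a_i\geq0$ and $c_i\in p^{-a_i}\Z$, with $a_0=0$ and $c_0=1$,
\end{itemize}
satisfying the following conditions.

\noindent (i) $t_j\equiv t_i$ modulo $m_i=(p-1)p^{a_i+Nt_i}$, for all $i\leq j$.

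\noindent (ii) The rational class
$$x_j=\sum_{i=0}^jc_i\,p^{(n-1-t_i)(j-i)}\,b_i$$
lies in the lattice $K_0(\Omega Y_j)$.
\end{lem}

\begin{proof}
Start with $Y_0=S^{2n+1}$ and $F_0=\alpha$. Suppose that we have reached stage $j<N$. By (\ref{weights}),
$$V^{-1}x_j=\sum_{i=0}^jc_i\,p^{(n-1-t_i)(j-i)-t_i}\,b_i .$$
Let $y$ be the image of this rational class in $M(\Omega Y_j)$. It is primitive because the $b_i$ are spherical, and $Vy=0$ by (ii).

We check that $y$ is $t_j$--fixed. The coefficient of $b_i$ above has $p$--adic valuation at least $-a_i-Nt_i$. The operation $\psi^k_{t_j}-1$ multiplies $b_i$ by $k^{t_j-t_i}-1$, and this is divisible by $p^{a_i+Nt_i}$, by (i). So $(\psi^k_{t_j}-1)V^{-1}x_j$ lies in the lattice, as required.

By Theorem \ref{key}, there is a $t_j$--fixed $z\in h_0(\Omega Y_j)$ with $p\lambda z=py$. Let $a$ and $d$ be given by Lemma \ref{realize}. Using (\ref{assumption}), choose $t\in\mathcal T$ with $t>t_j$ and
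$$t\equiv t_j\pmod{d\,m_0m_1\cdots m_j},$$
and so large that the lemma provides a map $f:P^{2t}(p^a)\ra\Omega Y_j$ with $p^\epsilon\lambda z$ in its image. Set $t_{j+1}=t$ and $a_{j+1}=a$. Then (i) holds at stage $j+1$.

Let $\gamma\in\pi_{2t}(Y_j)$ be adjoint to the restriction of $f$ to the bottom cell, and put
$$Y_{j+1}=Y_j\cup_{p^r\gamma}e^{2t+1}.$$
This is admissible, since $q^2$ divides $p^r$. We have $p^a\gamma=0$, so $F_j\circ\gamma$ is $p$--primary torsion. As $t\in\mathcal T$, it is killed by $p^r$. Hence $F_j$ extends to a map $F_{j+1}:Y_{j+1}\ra X$.

The map $p^rf:P^{2t}(p^a)\ra\Omega Y_{j+1}$ is null on the bottom cell. So it factors through a map $S^{2t}\ra\Omega Y_{j+1}$, whose Hurewicz image we take to be $b_{j+1}$. The image of $(p^rf)_*$ in $M(\Omega Y_{j+1})$ therefore consists of multiples of $p^{-a}b_{j+1}$. It also contains the image of
$$p^{r+\epsilon}\lambda z=p^{n-1}\lambda z=p^{n-1}y.$$
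Thus there is $c_{j+1}\in p^{-a}\Z$ such that
$$p^{n-1}V^{-1}x_j+c_{j+1}b_{j+1}\in K_0(\Omega Y_{j+1}),$$
where $b_0,\dots,b_j$ have been pushed forward to $\Omega Y_{j+1}$. This class is $x_{j+1}$.
\end{proof}

Now consider the homomorphism
$$(g\circ\Sinfty\Omega F_N)_*:K_0(\Omega Y_N)\ra K_0(S^{2n})=\Z_{(p)}.$$
It sends $b_0$ to $\Delta$. It sends $b_i$ to zero for $i>0$, since the stable stem of degree $2t_i-2n>0$ is finite. The coefficient of $b_0$ in $x_N$ is $p^{-N}$, so $x_N$ goes to $p^{-N}\Delta$. This is not in $\Z_{(p)}$. Hence (\ref{assumption}) is false, and Theorem \ref{main} is proved.

\begin{proof}[Proof of Corollary \ref{spheres cor}]
If $m=2n+1$, then $n\geq11$ and $\exp_p(S^m)=p^n$ \cite{cmn,neis}, so Theorem \ref{main}(a) applies. If $m$ is even, then $\Omega S^m\simeq S^{m-1}\times\Omega S^{2m-1}$ at $p$, and so $\exp_p(S^m)=p^{m-1}$. By Lemma \ref{odd lemma}, the theorem applies with some $n\geq m-1$.
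\end{proof}

\section{Gaps in the torsion}\label{gaps section}

We now prove Theorem \ref{gaps}. If $\pi_*(X)\otimes\Q$ is infinite dimensional, then $\pi_{2n+1}(X)$ is infinite for some $n\geq24$, by Lemma \ref{odd lemma}. Theorem \ref{main} then gives $p$--torsion in an arithmetic progression of degrees, and we are done.

The remaining case follows from known facts about periodic homotopy groups. These facts do not suffice for the first case, because homotopy groups with finite coefficients also detect free summands.

\begin{lem}\label{periodic}
If $X$ is a simply connected finite complex with $\tilde H_*(X;\Z/p)\neq0$, then its $v_h$--periodic homotopy groups are nonzero for some $h\geq1$.
\end{lem}

\begin{proof}
Barthel, Heuts and Meier \cite{bhm} show that a map of simply connected finite complexes is a $p$--local equivalence if it is an isomorphism on rational homotopy and on $v_h$--periodic homotopy for all $h\geq1$. Applied to $X\ra *$, this proves the lemma when $X$ is rationally trivial.

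Otherwise $\bar K_0(X)\oplus\bar K_1(X)$ is finite and nonzero. Suppose that $\Phi X\simeq*$. By \cite[\S4]{b01}, a sufficiently highly connected space $Z$ with $p$--torsion homotopy groups and $\Phi Z\simeq*$ is $\bar K$--acyclic. Apply this to the fiber of $X\langle m\rangle\ra X\langle m\rangle[1/p]$, where $X\langle m\rangle$ is the $m$--connected cover and $m$ is large. This fiber has the same mod $p$ homology as $X\langle m\rangle$, so $X\langle m\rangle$ is $\bar K$--acyclic. The spaces $K(\pi,i)$ with $i\geq3$ are also $\bar K$--acyclic \cite{anh}, and therefore $X\ra K(\pi_2(X),2)$ is a $\bar K$--equivalence. But $\bar K_*(K(\pi_2(X),2))$ is zero if $\pi_2(X)$ is finite \cite{anh}, and otherwise it contains the infinite group $\bar K_0(\mathbb CP^\infty)$. This is a contradiction.
\end{proof}

Suppose now that $\pi_i(X)$ is finite for all large $i$. By the lemma, there are a finite suspension $C$ with $p$--torsion reduced homology, a map $v:\Sigma^dC\ra C$ with $d>0$, and a map $f:C\ra X$, such that $f\circ v^j$ is essential for all $j$. By obstruction theory, for each $j$ there is an $i$ with $\tilde H^i(\Sigma^{jd}C;\pi_i(X))\neq0$. Then $jd\leq i\leq jd+\dim C$, and, when $j$ is large, the finite group $\pi_i(X)$ must have order divisible by $p$. This completes the proof of Theorem \ref{gaps}.

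\appendix

\section{Proof of the comparison with a wedge of spheres}\label{appendix}

We first record a standard consequence of the properties of $\Phi$. It reduces questions about $\bar h_*$ to questions about an iterated loop space.

\begin{lem}\label{retract}
$\bar h_*(Z)$ is a natural retract of $\bar K_{*-\ell}(\Omega^\ell Z)$.
\end{lem}

\begin{proof}
Let $C=P^\ell(p)$. The pinch map and ($\Phi$2) give natural maps
$$\Omega^\ell Z\ra\Map_*(C,Z)\ra\Oinfty F(C,\Phi Z).$$
The functor $\Phi$ takes the first to the reduction $\Sigma^{-\ell}\Phi Z\ra\Sigma^{-\ell}\Phi Z\sm S/p$. This is naturally split injective on $\bar K_*$, since $p$ is null on $\bar K$. It takes the second to an equivalence, since it does so to each map of the telescope in ($\Phi$2). Finally, the target is an infinite loop space, so $\Phi$ of the composite factors naturally through $\lambda:\Sigma^{-\ell}\Phi Z\ra L\Sinfty\Omega^\ell Z$.
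\end{proof}

\begin{proof}[Proof of Proposition \ref{comparison}(i)]
Let $R$ be the $E_{\ell+1}$--ring $S/q$. Left $R$--modules form an $E_\ell$--monoidal category, and $R\sm-$ is an $E_\ell$--monoidal functor that preserves colimits. Let $\F$ be the free $E_\ell$--algebra functor on $R$--modules. By May's approximation theorem \cite{may},
$$\F(R\sm A)\simeq R\sm(\Omega^\ell\Sigma^\ell A)_+,$$
naturally in the connected space $A$. The $\ell$--fold bar construction takes the augmented algebra $\F(E)$ to $R\vee\Sigma^\ell E$. It takes $R\sm(\Omega^\ell Z)_+$ to $R\sm Z_+$ when $Z$ is $\ell$--connected. These identifications are natural, and they agree for $E=R\sm A$ and $Z=\Sigma^\ell A$. See \cite[\S\S3.1.3, 5.2.3, 5.2.6, 7.1.2]{lurie}.

The maps $W'\xra{\iota}W\xra{\pi}Y^0$ are the $\ell$--fold suspensions of the analogous maps $A'\xra{\iota}A\xra{\pi}A^0$ of connected spaces. Since $q=0$ in $\pi_0(R)$, the $R$--module map $R\sm\pi\iota$ has a section, and $R\sm\iota$ is null on the bottom cells. Working one wedge summand at a time, we get an $R$--module map $s:R\sm A^0\ra R\sm A$ with
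\begin{equation}\label{factor}
R\sm\iota\simeq s\circ(R\sm\pi\iota).
\end{equation}
Composing with $R\sm\pi$ and using the section, we see that $(R\sm\pi)\circ s$ is the identity. So $(R\sm\phi)\circ\Sigma^\ell s:R\sm Y^0\ra R\sm Y$ respects the skeleta, and has degree one on each cell. It is therefore an equivalence.

Let $\chi$ be the composite
$$R\sm(\Omega^\ell Y^0)_+\xra{\F(s)}R\sm(\Omega^\ell W)_+\xra{\Omega^\ell\phi}R\sm(\Omega^\ell Y)_+.$$
We have just shown that the $\ell$--fold bar construction of $\chi$ is an equivalence. The bar construction reflects equivalences between algebras whose augmentation ideals are 0--connected: by the skeletal filtration, the lowest nonzero homotopy group of the cofiber of a map reappears one degree higher. Applying this $\ell$ times shows that $\chi$ is an equivalence.

By (\ref{factor}), the map $R\sm\Omega^\ell(\phi\iota)_+$ is the split epimorphism $R\sm\Omega^\ell(\pi\iota)_+$ followed by $\chi$. So the functor $Z\mapsto\bar K_*(R\sm(\Omega^\ell Z)_+)$ takes $\phi\iota$ and $\pi\iota$ to surjections with the same kernel. This property passes to natural retracts of the functor. Up to a shift of degree, $\bar h_*(\Omega Z)$ is such a retract, by Lemma \ref{retract} and the splitting $\bar K\sm R\simeq\bar K\vee\Sigma\bar K$.
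\end{proof}

\begin{proof}[Proof of Proposition \ref{comparison}(ii) and (iii)]
Write $W'=\Sigma C'$ and $W=\Sigma C$, where $C'$ and $C$ are wedges of even dimensional Moore spaces. By the James splitting and the K\"unneth theorem, $\bar K_*((\Omega W')_+)$ is the tensor algebra on $\bar K_*(C')$, and similarly for $W$. The odd classes of $\bar K_*(C')$ come from the bottom cells, on which $\iota$ has degree $q$. So $\iota_*$ kills them, and hence kills every word of odd degree. This is (ii).

Similarly, $K_*((\Omega W)_+;\Z/q^2)$ is generated as an algebra by odd classes $u_i$ and even classes $v_i$, carried by $P^{2t_i}(q^2)\subseteq C$. Both $\phi_*$ and $\pi_*$ kill the $u_i$, since $G$ and $G^0$ are even. We normalize $v_i$ so that $\pi_*v_i$ is the reduction of the standard generator $y_i^0$ of the tensor algebra $K_0(G^0_+)$.

Give $G$ a cell structure with only even cells. The class $\phi_*v_i$ comes from the $2t_i$--skeleton, and we lift it to an integral class $y_i$ on that skeleton. The leading term of $y_i$ lies in $H_{2t_i}(G;\Z_{(p)})$, and it suspends to a generator of $H_{2t_i+1}(Y;\Z_{(p)})$, because $\phi$ has degree one on the top cells. So these leading terms freely generate the algebra $H_*(G;\Z_{(p)})$. By the skeletal filtration, the $y_i$ freely generate $K_0(G_+)$.

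Let $\Theta:K_0(G_+)\ra K_0(G^0_+)$ be the algebra isomorphism with $\Theta y_i=y_i^0$. Then $\Theta\phi_*=\pi_*$ on $K_0(\Omega W;\Z/q^2)$, and both $\phi_*$ and $\pi_*$ are onto with these coefficients. Each $v_i$ is carried by a suspension, so $y_i$ is primitive modulo $q^2$. Hence $\Theta$ is an isomorphism of Hopf algebras modulo $q^2$, which gives the claim about primitives.

Since $\Sigma\Omega W$ is a wedge of mod $q^2$ Moore spaces, the map $K_0(\Omega W;\Z/q^2)\ra M(\Omega W)$ is onto. Thus $\Theta\phi_*=\pi_*$ on $M(\Omega W)$, and $\phi_*M(\Omega W)=M(G)[q^2]$. As $V$ and $\psi^k_s$ commute with $\phi_*$ and $\pi_*$, they commute with $\Theta$ on this subgroup.
\end{proof}

\end{document}
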